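\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\im}{im}
\newcommand{\oN}{\overline{N}}
\newcommand{\oQ}{\overline{Q}}
\newcommand{\onu}{\overline{\nu}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\pf}{\noindent{\sc Proof:} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}{\bf Simple modules over mod $p$ Hecke algebras of arbitrary level}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
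\end{center}

\begin{abstract} Let $G$ be a connected reductive group over a non-archimedean local field of residue characteristic $p$, and let $k$ be an algebraically closed field of characteristic $p$. We classify the simple modules over the Hecke algebra $\End_G(\ind_J^G\sigma)$, for every compact open subgroup $J$ and every finite dimensional smooth $k$-representation $\sigma$ of $J$. They are finite dimensional, and they are parametrized by parabolic subgroups together with data from the modular representation theory of finite groups. For trivial $\sigma$ we realize them as the images of an explicit intertwining operator, and we show that they form finitely many families. As a consequence, only finitely many simple Hecke modules of a given level occur in the supersingular representations of $G$ with a given central character.
\end{abstract}

\tableofcontents

\section{Introduction}

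Let $F$ be a non-archimedean local field with ring of integers ${\mathcal O}$, uniformizer $\varpi$ and residue field ${\mathbb F}_q$ of characteristic $p$. Let $G$ be the group of $F$-points of a connected reductive $F$-group, and let $k$ be an algebraically closed field of characteristic $p$. A compact open subgroup $J$ of $G$ and a finite dimensional smooth $k$-representation $\sigma$ of $J$ give rise to the Hecke algebra
$$\cH(G,J,\sigma)=\End_G(\ind_J^G\sigma).$$
For trivial $\sigma$ we write $\cH(G,J)$. We solve the problem of classifying the simple modules over these algebras.

The answer is known at low level. If $J$ is a special parahoric subgroup and $\sigma$ is irreducible, it comes from the mod $p$ Satake isomorphism of Herzig \cite{hersat} and Henniart and Vign\'eras \cite{hvsat}. If $J$ is a pro-$p$ Iwahori subgroup, Ollivier \cite{oll} and Vign\'eras \cite{vig3} determined the supersingular simple modules, and Abe \cite{abe} described all simple modules in terms of these. The latter works rest on the Iwahori--Matsumoto and Bernstein presentations of the algebra. We know of no classification at general level, where such presentations are not available. Our argument uses none, and it requires no hypothesis on $F$, $G$, $p$, $J$ or $\sigma$.

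Here is the result for trivial $\sigma$. Consider triples $(Q,U,V)$, where $Q=MN$ is a standard parabolic subgroup, $U$ is an open pro-$p$ subgroup of $M$ taken up to conjugacy, and $V$ is a simple $k[W]$-module for $W=\Norm_M(U)/U$. The group $W$ is finite modulo its center. For an $M$-set ${\mathsf Y}$ with compact open stabilizers and finitely many orbits put
$$S_{U,V}(k[{\mathsf Y}])=\bigoplus_{y\in W\backslash{\mathsf Y}^U}\Big(\sum_{w\in W_y}w\Big)V,$$
where $W_y$ is the stabilizer of $y$. This space is functorial in the permutation module $k[{\mathsf Y}]$. Let $\oN$ be opposite to $N$. Counting the points of $G/J$ common to an $\oN$-orbit and an $N$-orbit gives a map
$$R:k[\oN\backslash G/J]\longrightarrow k[N\backslash G/J],\qquad \overline y\mapsto\sum_y|y\cap\overline y|\cdot y;$$
the sum turns out to be finite modulo $p$. We prove that the non-zero ones among the images of the maps $S_{U,V}(R)$ form a complete list, without repetition, of the simple $\cH(G,J)$-modules (Theorem \ref{explicit}). In shape this is a Langlands classification. (For a valued coefficient field of characteristic different from $p$, a Langlands quotient theorem is due to Dat \cite{dat}.) For general $\sigma$ the parameter has one more entry, an indecomposable representation of $U$ (Theorem \ref{main}).

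For fixed $J$ and trivial $\sigma$, only finitely many pairs $(Q,U)$ contribute (Theorem \ref{finite}). Whether a given triple contributes is decided by the rank of a finite matrix. We do not evaluate this rank in closed form for all $J$. We do find the contributing triples for the principal congruence subgroups of ${\rm GL}_d(F)$, where they are independent of the congruence level. The theory also applies to supersingular representations $\pi$ of $G$. Such representations can depend on continuous parameters, see \cite{bp}. Nevertheless, for a fixed central character, the composition factors of $\pi^J$ all belong to one finite list (Corollary \ref{susi}).

The proof treats all $(J,\sigma)$ at once, by studying functors on the category of compact inductions. For finite groups this point of view goes back to Yoshida \cite{yos} and to Th\'evenaz and Webb \cite{tw}. The pairs $(U,V)$ are the analogues of the parameters of simple cohomological Mackey functors in \cite{tw}. Lemma \ref{brauer} adapts the Brauer construction and the theory of vertices, sources and multiplicity modules of Green and Puig, see \cite{bro}, \cite{the}.

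The finite group arguments start from a minimal subgroup on which a given functor is non-zero. For a $p$-adic group there need not be one. The main step is to show that a Hecke operator supported on a long double coset, at any level, factors through a long stretch of a periodic chain of subgroups $z^mJ_0z^{-m}$ (Proposition \ref{factor}). The limit along such a chain is a parabolic induction. This kind of comparison originates with Barthel and Livn\'e \cite{bl} and was developed in \cite{hergln} and \cite{hvcomp}; the version we need is due to Hoff, Meier and Spie{\ss} \cite{hms}. So a simple functor either comes from a proper Levi subgroup, or it has a minimal subgroup after all.

Section 2 sets up the category of functors. In section 3 we introduce the periodic chains, use them to define an analogue of Emerton's ordinary parts \cite{em}, and prove the factorization statement. Section 4 contains the classification. In section 5 we make it explicit for trivial $\sigma$ and prove the finiteness results. Section 6 works out two examples.

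\section{Hecke algebras and functors}

\subsection{Compact inductions}

All representations are smooth and over $k$. Fix a real valued Haar measure $\vol$ on $G$; it is invariant under conjugation. A {\it pair} $(H,\rho)$ in $G$ consists of a compact open subgroup $H$ and a finite dimensional representation $\rho$ of $H$. We write $\ind(H,\rho)=k[G]\otimes_{k[H]}\rho$. Let $\cC_G$ be the full subcategory of $G$-representations formed by the finite direct sums of these.

For $g\in G$ put ${}^gH=gHg^{-1}$, and let ${}^g\rho$ be the space of $\rho$ with $ghg^{-1}$ acting as $h$. There is an isomorphism
$$c_g:\ind({}^gH,{}^g\rho)\longrightarrow\ind(H,\rho),\qquad 1\otimes v\mapsto g\otimes v.$$
Given pairs $(H_1,\rho_1)$, $(H_2,\rho_2)$ and $\phi\in\Hom_{H_1\cap H_2}(\rho_1,\rho_2)$, define
$$\langle\phi\rangle:\ind(H_1,\rho_1)\longrightarrow\ind(H_2,\rho_2),\qquad 1\otimes v\mapsto\sum_{h\in H_1/(H_1\cap H_2)}h\otimes\phi(h^{-1}v).$$
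Put $X=\ind(H_1,\rho_1)$ and $X'=\ind(H_2,\rho_2)$. The {\it coefficients} $f(g):\rho_1\to\rho_2$ of a morphism $f:X\to X'$ are defined by $f(1\otimes v)=\sum_{g\in G/H_2}g\otimes f(g)v$. For $h_i\in H_i$, and for a further morphism $f':X'\to\ind(H_3,\rho_3)$, we have
\begin{gather}f(h_1gh_2)=h_2^{-1}f(g)h_1^{-1},\qquad (f'f)(g)=\sum_{x\in G/H_2}f'(x^{-1}g)f(x).\label{conv}\end{gather}
Let $\Hom(X,X')_g$ be the space of morphisms whose coefficients vanish outside $H_1gH_2$. It is finite dimensional and consists of the $c_g\langle\phi\rangle$ with $\phi\in\Hom_{H_1\cap{}^gH_2}(\rho_1,{}^g\rho_2)$. The space $\Hom_G(X,X')$ is the direct sum of these subspaces over $H_1\backslash G/H_2$.

\begin{lem}\label{compose} Let $(H_i,\rho_i)$, $i=1,2,3$, be pairs with
$$H_1\cap H_3\subset H_2\qquad\mbox{and}\qquad H_2=(H_1\cap H_2)(H_2\cap H_3).$$
Then $\langle\psi\rangle\langle\phi\rangle=\langle\psi\phi\rangle$ for all $\phi\in\Hom_{H_1\cap H_2}(\rho_1,\rho_2)$ and $\psi\in\Hom_{H_2\cap H_3}(\rho_2,\rho_3)$.
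\end{lem}

\pf By hypothesis the map $(H_1\cap H_2)/(H_1\cap H_3)\to H_2/(H_2\cap H_3)$ is bijective. So $\langle\psi\rangle\langle\phi\rangle$ sends $1\otimes v$ to the sum of the $hh'\otimes\psi\phi(h'^{-1}h^{-1}v)$, with $h\in H_1/(H_1\cap H_2)$ and $h'\in(H_1\cap H_2)/(H_1\cap H_3)$. The products $hh'$ represent $H_1/(H_1\cap H_3)$.\eop

\subsection{Simple functors}

Let $\cF_G$ be the abelian category of $k$-linear covariant functors from $\cC_G$ to $k$-vector spaces. For $S\in\cF_G$, $f:X\to X'$ and $v\in S(X)$ we write $fv$ for $S(f)v$. Thus $S(X)$ is a left $\End_G(X)$-module. The next lemma is standard.

\begin{lem}\label{simple} (a) If $S$ is simple and $0\ne v\in S(X)$, then $S(X')=\Hom_G(X,X')v$ for all $X'$.

(b) If $S$ is simple and $S(X)\ne0\ne S(X')$, then some endomorphism of $X$ which factors through $X'$ is non-zero on $S(X)$.

(c) The assignment $S\mapsto S(X)$ is a bijection from the isomorphism classes of simple functors with $S(X)\ne0$ to those of simple $\End_G(X)$-modules.
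\end{lem}

\pf The right hand side in (a) defines a non-zero subfunctor, whence (a). Applying (a) twice gives (b). Also by (a), the module $S(X)$ is simple or zero. Conversely let $E$ be a simple module. The functor $T=\Hom_G(X,-)\otimes_{\End_G(X)}E$ is generated by $T(X)=E$. Its proper subfunctors are therefore those which vanish at $X$. So $T$ has a unique simple quotient, and this quotient has value $E$ at $X$. Any simple $S$ with $S(X)\cong E$ receives a non-zero map from $T$.\eop

Let $\widehat\cC_G$ be the full subcategory of representations which are filtered colimits of objects of $\cC_G$. For $X=\ind(H,\rho)$ the functor $\Hom_G(X,-)=\Hom_H(\rho,-)$ commutes with filtered colimits of smooth representations. Hence $\widehat\cC_G$ is the ind-completion of $\cC_G$. Every $S\in\cF_G$ therefore extends, uniquely up to unique isomorphism, to a functor on $\widehat\cC_G$ which commutes with filtered colimits. We call the extension $S$ again. Evaluation at any object of $\widehat\cC_G$ is exact on $\cF_G$.

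\section{Periodic chains of subgroups and the functor $O_Q$}

\subsection{Periodic chains}

Fix a maximal split torus $A$ of $G$ and a minimal parabolic subgroup containing it. For a standard parabolic subgroup $Q=MN$ let $\oQ=M\oN$ be its opposite. Write $\pr$ for the projections of $Q$ and $\oQ$ to $M$. Put $\Lambda=\{\lambda(\varpi)\,|\,\lambda\in X_*(A)\}$, and let $\Lambda_M$ be the subgroup of $\Lambda$ on which the roots of $M$ are trivial. It is central in $M$ and cocompact in the center of $M$.

Suppose that $z_n\in\Lambda_M$ and that $|\alpha(z_n)|\to\infty$ for all roots $\alpha$ of $N$. Then $z_n^{-1}\nu z_n\to1$ and $z_n\onu z_n^{-1}\to1$, uniformly for $\nu$ and $\onu$ in compact subsets of $N$ and $\oN$.\medskip

{\bf Definition:} Let $(U,\tau)$ be a pair in $M$. A {\it chain} for $(Q,U,\tau)$ consists of

(1) a compact open subgroup $J_0=\oN_0UN_0$ of $G$, where $\oN_0=J_0\cap\oN$ and $N_0=J_0\cap N$, such that $\tau$ extends to a representation of $J_0$ trivial on $\oN_0$ and $N_0$;

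(2) an element $z\in\Lambda_M$ with $|\alpha(z)|>1$ for all roots $\alpha$ of $N$, such that ${}^zN_0\supset N_0$ and ${}^z\oN_0\subset\oN_0$.

\begin{lem}\label{exist} Chains exist. If $Q\ne G$, then $\vol(J_0)$ can be made arbitrarily small.
\end{lem}

\pf There are arbitrarily small compact open subgroups $K$ with an Iwahori decomposition $K=(K\cap\oN)(K\cap M)(K\cap N)$, see \cite{ren}, V.5.2. Take one with $K\cap M\subset\ker\tau$. The intersection $K'$ of its finitely many $U$-conjugates again has an Iwahori decomposition, because $\oN\times M\times N\to G$ is injective. Put $J_0=K'U$, and extend $\tau$ through $J_0/K'=U/(U\cap K')$. For $z$ take a high power of any element satisfying the first condition in (2). As $K$ shrinks, $KU$ shrinks to $U$, which has measure zero if $M\ne G$.\eop

Fix a chain. For $m\in{\mathbb Z}$ let $J_m=\oN_mUN_m$ be the conjugate of $J_0$ by $z^m$. The $N_m$ increase with $m$, and the $\oN_m$ decrease. Each of the two families has trivial intersection, and their unions are $N$ and $\oN$. Regard $\tau$ as a representation of $J_m$ trivial on $\oN_m$ and $N_m$. Put
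$$X_m=\ind(J_m,\tau),\qquad t_{m,m'}=\langle{\rm id}_\tau\rangle:X_m\to X_{m'}\quad(m\le m').$$
Thus $t_{m,m'}(1\otimes v)=\sum_{\onu\in\oN_m/\oN_{m'}}\onu\otimes v$. By Lemma \ref{compose} the $t_{m,m'}$ form a direct system. The isomorphisms $c_z:X_{m+1}\to X_m$ commute with them. Putting $\Phi=c_zt_{0,1}\in\End_G(X_0)$, we therefore have
\begin{gather}\Phi^m=c_{z^m}t_{0,m}\in\End(X_0)_{z^m},\qquad t_{-m,0}=\Phi^mc_{z^{-m}}\qquad(m\ge0).\label{power}\end{gather}

For $F$ of characteristic $0$, the following is the comparison theorem of \cite{hms} (Theorem B there). We include a short proof which is valid for all $F$.

\begin{lem}\label{colim} $\varinjlim_mX_m\cong\Ind_Q^G\ind_U^M\tau$.
\end{lem}

\pf Identify $X_m$ with the space of compactly supported functions $\xi:G\to\tau$ such that $\xi(gj)=j^{-1}\xi(g)$ for $j\in J_m$. Evaluation on the elements $1\otimes v$ shows that
$$(t_{m,m'}\xi)(g)=\sum_{\nu\in N_{m'}/N_m}\xi(g\nu).$$
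By induction in stages, $\Ind_Q^G\ind_U^M\tau$ is the space of locally constant functions $\eta:G\to\tau$, compactly supported modulo $UN$, with $\eta(ga\nu)=a^{-1}\eta(g)$ for $a\in U$, $\nu\in N$. Send $\xi\in X_m$ to the function $\eta(g)=\sum_{\nu\in N/N_m}\xi(g\nu)$. These maps are $G$-equivariant and compatible with the $t_{m,m'}$. The image of $1\otimes v$ is supported on $\oN_mUN$ and takes the value $a^{-1}v$ at $\onu a\nu$; in particular the maps land in the stated space.

The $\oN$-translates of these particular functions, for all $m$, span the functions supported on $\oN UN$. The $G$-translates of this open set cover $G$. So the map from the colimit is onto.

Now let $\xi\in X_m$ have support $C$ and image $\eta=0$. Choose $m'\ge m$ with $N\cap C^{-1}C\subset N_{m'}$. Then $t_{m,m'}\xi$ agrees with $\eta$ on $C$. It is right $N_{m'}$-invariant and supported on $CN_{m'}$. Hence it is zero.\eop

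\subsection{The functors $O_Q$ and $I_Q$}

The functor $\Ind_Q^G$ has the left adjoint $L_Q=(-)_N$. Both commute with filtered colimits. We use two facts specific to characteristic $p$. First, $\Ind_Q^G$ is fully faithful \cite{vigadj}; that is, the counit $L_Q\Ind_Q^G\to{\rm id}$ is an isomorphism. Second, for standard parabolic subgroups $Q=MN$ and $Q'=M'N'$ there is an isomorphism of functors (\cite{ahv}, Theorem 1.2)
\begin{gather}L_Q\Ind_{Q'}^G\cong\Ind_{Q'\cap M}^ML_{Q\cap M'}.\label{geom}\end{gather}

By the Mackey formula, $L_Q\ind(H,\rho)$ is the direct sum, over the finite set of $g\in Q\backslash G/H$, of the representations of $M$ compactly induced from the pairs $(\pr({}^gH\cap Q),({}^g\rho)_{{}^gH\cap N})$. So $L_Q$ maps $\cC_G$ to $\cC_M$. By Lemma \ref{colim}, $\Ind_Q^G$ maps $\widehat\cC_M$ to $\widehat\cC_G$. We thus have exact functors
$$O_Q:\cF_G\to\cF_M,\quad S\mapsto S\circ\Ind_Q^G,\qquad\quad I_Q:\cF_M\to\cF_G,\quad S'\mapsto S'\circ L_Q.$$
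The unit and counit of $(L_Q,\Ind_Q^G)$ induce maps $S\to I_QO_QS$ and $O_QI_QS'\to S'$ which satisfy the triangle identities. Hence $O_Q$ is left adjoint to $I_Q$, and $O_QI_QS'\to S'$ is an isomorphism. Transitivity of parabolic induction gives $O_{Q'\cap M}O_Q\cong O_{Q'}$ for $Q'\subset Q$.

Let $Y=\ind_U^M\tau$ and choose a chain for $(Q,U,\tau)$. Then
\begin{gather}(O_QS)(Y)=\varinjlim S(X_m)\cong S(X_0)[\Phi^{-1}].\label{loc}\end{gather}
If $S(X_0)$ is finite dimensional, then by Fitting's lemma its subspace $\bigcap_{m\ge0}\Phi^mS(X_0)$ maps isomorphically onto this localization.\medskip

{\bf Definition:} A functor $S\in\cF_G$ is {\it cuspidal} if $O_QS=0$ for all $Q\ne G$.

\begin{pro}\label{socle} (a) If $S\in\cF_G$ is simple and $O_QS\ne0$, then $O_QS$ is simple and $S$ embeds into $I_QO_QS$.

(b) Let $S'\in\cF_M$ be simple with finite dimensional values. Then $I_QS'$ has a unique simple subfunctor $S$, and $O_QS\cong S'$. If $S'(\ind_U^M\tau)\ne0$, then for every chain for $(Q,U,\tau)$ the functor $S$ is generated by the non-zero space
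$$E=\bigcap_{m\ge0}\Phi^m(I_QS')(X_0).$$
\end{pro}

\pf (a) Let $\beta:O_QS\to S''$ be a non-zero morphism. Its adjoint $S\to I_QS''$ is non-zero, hence injective. Applying the exact functor $O_Q$ shows that $\beta$ is injective. So $O_QS$ is simple. Taking $\beta={\rm id}$ gives the embedding.

(b) Let $0\ne T\subset I_QS'$. By adjunction the inclusion $O_QT\to O_QI_QS'\cong S'$ is non-zero. Hence it is an isomorphism. By (\ref{loc}), the subspace $\bigcap_m\Phi^mT(X_0)$ of $E$ has the same dimension as $E$, namely $\dim S'(\ind_U^M\tau)>0$. So $E\subset T(X_0)$. The subfunctor generated by $E$ is thus contained in every non-zero subfunctor.\eop

\subsection{Long double cosets}

Call a set of double cosets in $H_1\backslash G/H_2$ {\it bounded} if it is finite modulo $\Lambda_G$.

\begin{pro}\label{factor} Let $X=\ind(H_1,\rho_1)$ and $X'=\ind(H_2,\rho_2)$, and let ${\mathcal D}\subset H_1\backslash G/H_2$ be unbounded. Then there exist a standard parabolic subgroup $Q=MN\ne G$, a pair $(U,\tau)$ in $M$, a chain for $(Q,U,\tau)$, a morphism $\iota:X\to X_0$ and a sequence $H_1g_nH_2\in{\mathcal D}$ with the following property. For each $m\ge0$ and all sufficiently large $n$, every element of $\Hom(X,X')_{g_n}$ factors through $\Phi^m\iota$. If $\rho_1$ is the trivial character, so is $\tau$.
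\end{pro}

\pf {\it Step 1: the parabolic subgroup.} Let $\Lambda^+$ be the set of $a\in\Lambda$ with $|\alpha(a)|\ge1$ for all simple roots $\alpha$. By the Cartan decomposition, $G=\Omega\Lambda^+\Omega$ for a compact set $\Omega$. So ${\mathcal D}$ contains a sequence $H_1xa_nyH_2$ with fixed $x,y$ and with $a_n\in\Lambda^+$ pairwise distinct modulo $\Lambda_G$. Passing to a subsequence, we may assume for each simple root $\alpha$ that $|\alpha(a_n)|$ is constant or tends to infinity. The roots of the first kind define a standard parabolic subgroup $Q=MN$.

Then $z_n=a_na_1^{-1}$ lies in $\Lambda_M$, which forces $Q\ne G$. Moreover $|\alpha(z_n)|\to\infty$ for all roots $\alpha$ of $N$. Conjugating $(H_1,\rho_1)$ by $x^{-1}$ and $(H_2,\rho_2)$ by $a_1y$, we may assume that our double cosets are the $H_1z_nH_2$. Write $(H^{(n)},\rho^{(n)})$ for the conjugate of $(H_2,\rho_2)$ by $z_n$, and put $D_n=H_1\cap H^{(n)}$. We have to factor $\langle\phi\rangle$ for $\phi\in\Hom_{D_n}(\rho_1,\rho^{(n)})$.

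{\it Step 2: the chain.} Put
$$U=\pr(H_1\cap Q)\cap\pr(H_2\cap\oQ),\qquad B_1=H_1\cap UN,\qquad B_2=H_2\cap\oN U.$$
Both $B_1$ and $B_2$ project onto $U$. The group $U=B_1/(H_1\cap N)$ acts on the coinvariants $\tau=(\rho_1)_{H_1\cap N}$. Let $\theta:\rho_1\to\tau$ be the projection. Choose a chain for $(Q,U,\tau)$. Replacing $J_0$ by some $J_m$ with $m$ large, we may assume
$$\oN_0\subset\ker\rho_1\subset H_1,\qquad B_1\subset UN_0.$$
For $m\ge0$ we then have $H_1\cap J_m=\oN_mB_1$, and $\theta$ is equivariant for this group. Let $\iota_m=\langle\theta\rangle:X\to X_m$ and $\iota=\iota_0$. We have $H_1\cap J_m\subset J_0$. Also $J_0=\oN_0\cdot UN_0$, with $\oN_0\subset H_1$ and $UN_0\subset J_m$. So Lemma \ref{compose} gives $\iota_m=t_{0,m}\iota$. By (\ref{power}), factoring through $\Phi^m\iota$ is the same as factoring through $\iota_m$. We fix $m$ from now on.

{\it Step 3: $D_n\subset\oN_mQ$ for large $n$.} Suppose not. Along a subsequence we find $d_n\in D_n$ outside the open set $\oN_mQ$, such that $d_n\to d\in H_1$ and $d_n'=z_n^{-1}d_nz_n\to d'\in H_2$. The cell $\oN Q/Q$ is open and dense in $G/Q$. So there is a point $\xi$ such that both $\xi$ and $d'\xi$ lie in it. For large $n$ the points $d_n'\xi$ stay in a compact subset of the cell. Hence both $z_n\xi$ and $z_nd_n'\xi$ tend to the base point of $G/Q$. From $d_nz_n\xi=z_nd_n'\xi$ we get $d\in Q$. This contradicts $d_n\notin\oN_mQ$.

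{\it Step 4: the factorization.} Since $\oN_m\subset H_1$, Step 3 gives the first of the following statements for all large $n$. The others hold for large $n$ by compactness.

(i) $D_n\subset\oN_m(H_1\cap Q)$.

(ii) $N_m\subset\ker\rho^{(n)}$, and $\nu\in H^{(n)}$ whenever $a\nu\in H_1$ with $a\in M$, $\nu\in N$.

(iii) ${}^{z_n}B_2\subset\oN_mU$.

Let $d\in D_n$. By (i) we can write $d=\onu a\nu$ with $\onu\in\oN_m$ and $a\nu\in H_1\cap Q$. By (ii) we have $\onu a\in H^{(n)}\cap\oQ$. Hence $a\in U$ and $a\nu\in B_1$. Thus
\begin{gather}D_n\subset J_m.\label{one}\end{gather}
By (ii) and (iii) we have $J_m\cap H^{(n)}={}^{z_n}B_2\cdot N_m$. Since ${}^{z_n}B_2$ projects onto $U$, and since $\oN_m\subset H_1$, this gives
\begin{gather}J_m=(H_1\cap J_m)(J_m\cap H^{(n)}).\label{two}\end{gather}
Given $\onu a\in{}^{z_n}B_2$, choose $\nu\in N_0$ with $a\nu\in B_1$. Then $\onu a\nu\in D_n$. Therefore
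\begin{gather}J_m\cap H^{(n)}=D_nN_m.\label{three}\end{gather}

Now let $\phi\in\Hom_{D_n}(\rho_1,\rho^{(n)})$. The group $H_1\cap N$ is contained in $N_m$. By (ii) it lies in $D_n$ and acts trivially on $\rho^{(n)}$. Hence $\phi=\psi\theta$ with a linear map $\psi:\tau\to\rho^{(n)}$. This $\psi$ is $D_n$-equivariant, because $\phi$ and the surjection $\theta$ are. The group $N_m$ acts trivially on its source and target. By (\ref{three}), $\psi$ is equivariant for $J_m\cap H^{(n)}$. Finally (\ref{one}) and (\ref{two}) are the hypotheses of Lemma \ref{compose}, which gives $\langle\phi\rangle=\langle\psi\rangle\iota_m$.\eop

We obtain an analogue of Harish-Chandra's compact support criterion.

\begin{satz}\label{support} A functor $S\in\cF_G$ is cuspidal if and only if the following holds. For all $X=\ind(H_1,\rho_1)$, $X'=\ind(H_2,\rho_2)$ and $v\in S(X)$, the set of $H_1gH_2$ with $\Hom(X,X')_g\,v\ne0$ is bounded.
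\end{satz}

\pf Let $S$ be cuspidal, and suppose that this set is unbounded. Apply Proposition \ref{factor} to it. By (\ref{loc}) we have $\Phi^m\iota v=0$ for some $m$. So $\Hom(X,X')_{g_n}v=0$ for large $n$, a contradiction.

Conversely, assume the condition and consider a chain for some $Q\ne G$. The powers $z^m$ leave every set which is compact modulo the center of $G$. By (\ref{power}), $\Phi$ is locally nilpotent on $S(X_0)$. So $O_QS=0$ by (\ref{loc}).\eop

\begin{kor}\label{findim} A simple cuspidal functor has finite dimensional values.
\end{kor}

\pf The central subgroup $\Lambda_G$ acts on all objects of $\cC_G$, compatibly with all morphisms. So $k[\Lambda_G]$ acts on $S$. By Lemma \ref{simple}(a) and Theorem \ref{support}, each $S(X)$ is a finitely generated $k[\Lambda_G]$-module. Choose $X$ with $S(X)\ne0$. By Nakayama's lemma there is a maximal ideal ${\mathfrak m}$ with ${\mathfrak m}S(X)\ne S(X)$. Then ${\mathfrak m}S$ is a proper subfunctor, hence zero. As $k[\Lambda_G]/{\mathfrak m}=k$, the claim follows.\eop

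\section{The classification}

\subsection{Cuspidal functors}

Let $U'$ be an open subgroup of a profinite group $U$, and let $\phi$ be a $U'$-equivariant map between representations of $U$. Its {\it relative trace} is $\sum_{a\in U/U'}a\phi a^{-1}$.\medskip

{\bf Definition:} A pair $(U,\tau)$ in $G$ is a {\it source pair} if $U$ is pro-$p$, $\tau$ is indecomposable, and ${\rm id}_\tau$ is not a relative trace from a proper open subgroup of $U$.\medskip

By Higman's criterion, the last condition says that $\tau$ is not a direct summand of a representation induced from a proper open subgroup. The trivial character satisfies it.

Let $(U,\tau)$ be a source pair and put $X=\ind(U,\tau)$. Put
$$W(U,\tau)=\{g\in\Norm_G(U)\,|\,{}^g\tau\cong\tau\}/U.$$
The ring $\End_U(\tau)$ is local with residue field $k$. So for $g\in\Norm_G(U)$ the non-bijective elements of $\Hom_U(\tau,{}^g\tau)$ form a subspace. Its codimension is $1$ if $gU\in W(U,\tau)$, and $0$ otherwise. Let ${\mathfrak r}\subset\End_G(X)$ be the subspace of those $f$ for which no coefficient $f(g)$ with $g\in\Norm_G(U)$ is bijective.

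\begin{lem}\label{brauer} (a) Suppose that $f\in\End_G(X)$ factors through $\ind(H,\rho)$ and that $f\notin{\mathfrak r}$. Then there is an $x\in G$ such that $U\subset{}^xH$ and $\tau$ is a direct summand of ${}^x\rho|_U$.

(b) ${\mathfrak r}$ is a two-sided ideal, and ${\mathcal A}(U,\tau)=\End_G(X)/{\mathfrak r}$ is a twisted group algebra of $W(U,\tau)$. For trivial $\tau$ it is the group algebra of $\Norm_G(U)/U$, with $w$ corresponding to the map $gU\mapsto gw^{-1}U$.

(c) Let ${\mathfrak a}$ be the ideal spanned by the endomorphisms which factor through some $\ind(U',\rho)$ with $U'\subsetneq U$. Then a power of ${\mathfrak r}$ is contained in ${\mathfrak a}$.
\end{lem}

\pf (a) Write $f=f''f'$ with $f':X\to\ind(H,\rho)$, and let $g\in\Norm_G(U)$. By (\ref{conv}), $f(g)$ is the sum of the maps
$$\phi_x=f''(x^{-1}g)f'(x):\tau\longrightarrow{}^g\tau\qquad(x\in G/H),$$
and $\phi_{ax}=a\phi_xa^{-1}$ for $a\in U$. The $U$-orbit of $xH$ therefore contributes the relative trace of $\phi_x$ from $U\cap{}^xH$ to $U$. If this subgroup is proper, the trace is not bijective: otherwise composition with its inverse would exhibit ${\rm id}_\tau$ as a relative trace. So, modulo non-bijective maps,
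\begin{gather}f(g)\equiv\sum_{x\in(G/H)^U}f''(x^{-1}g)f'(x).\label{fixed}\end{gather}
If $f(g)$ is bijective, so is one of these terms. That term is a composite of $U$-equivariant maps $\tau\to{}^x\rho\to{}^g\tau$, which proves (a).

(b) Take $(H,\rho)=(U,\tau)$. Since conjugation preserves volumes, $(G/U)^U=\Norm_G(U)/U$. A term in (\ref{fixed}) is bijective if and only if both its factors are. Hence ${\mathfrak r}$ is an ideal. Give the image of $\End(X)_g$ in the quotient the degree $g^{-1}U$. Then the quotient is graded by $W(U,\tau)$, its homogeneous pieces are lines, and products of non-zero homogeneous elements are non-zero. So it is a twisted group algebra. For trivial $\tau$ the stated maps give a multiplicative basis.

(c) If $g\notin\Norm_G(U)$, then $U\cap{}^gU\ne U$. By Lemma \ref{compose} the elements of $\End(X)_g$ factor through $\ind(U\cap{}^gU,\tau)$, so they lie in ${\mathfrak a}$. Modulo ${\mathfrak a}$, the ideal ${\mathfrak r}$ is thus spanned by maps $1\otimes v\mapsto g\otimes\phi(v)$ with $g\in\Norm_G(U)$ and $\phi$ non-bijective. By the Harada--Sai lemma (\cite{ars}, VI.1), a composite of $2^d-1$ non-isomorphisms between indecomposable modules of length at most $d$ is zero. Take $d=\dim\tau$.\eop

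\begin{lem}\label{large} Let $S$ be simple. Let $X=\ind(H,\rho)$ with $H$ pro-$p$, and put $H_0=\ker\rho$. Suppose that $S(X)\ne0$ and $S(\ind(H',\rho'))\ne0$. Then there is a $g\in G$ such that $\End(X)_g\,S(X)\ne0$ and some conjugate of $H'$ contains $H_0\cap{}^gH_0$.
\end{lem}

\pf By Lemma \ref{simple}(b), some composite $f=f''f'$ through $\ind(H',\rho')$ is non-zero on $S(X)$. So there is a $g$ with $\End(X)_g\,S(X)\ne0$ and
$$0\ne f(g)=\sum_{x\in G/H'}f''(x^{-1}g)f'(x).$$
By (\ref{conv}) the terms are constant on the orbits of the pro-$p$ group $H_0\cap{}^gH_0$ in $G/H'$. Since $p=0$ in $k$, this group must have a fixed point.\eop

{\bf Definition:} Let $(U,\tau)$ be a source pair and $V$ a simple ${\mathcal A}(U,\tau)$-module. Let $S_{U,\tau,V}$ be the simple functor whose value at $\ind(U,\tau)$ is $V$ (Lemma \ref{simple}(c)). For trivial $\tau$ we write $S_{U,V}$.

\begin{satz}\label{cusp} (a) If $S_{U,\tau,V}(\ind(H,\rho))\ne0$, then for some $x\in G$ we have $U\subset{}^xH$, and $\tau$ is a direct summand of ${}^x\rho|_U$.

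(b) Let $(U,\tau)$ run through representatives of the conjugacy classes of source pairs in $G$, and let $V$ run through the simple ${\mathcal A}(U,\tau)$-modules up to isomorphism. Then $S_{U,\tau,V}$ runs exactly once through the simple cuspidal functors.
\end{satz}

\pf Statement (a) follows from Lemmas \ref{simple}(b) and \ref{brauer}(a). It implies that $S_{U,\tau,V}(\ind(H,\rho))=0$ whenever $\vol(H)<\vol(U)$. By Lemma \ref{exist} and (\ref{loc}), $S_{U,\tau,V}$ is therefore cuspidal. Suppose that $S_{U,\tau,V}\cong S_{U',\tau',V'}$. Applying (a) in both directions shows that $(U,\tau)$ and $(U',\tau')$ are conjugate. So they are the same representative, and evaluation at $\ind(U,\tau)$ gives $V\cong V'$.

Now let $S$ be simple and cuspidal. Choose $X=\ind(H,\rho)$ with $S(X)\ne0$. A Sylow pro-$p$ subgroup $H_p$ of $H$ is open, and $X$ is a direct summand of $\ind(H_p,\rho)$. So we may take $H$ to be pro-$p$. By Corollary \ref{findim} and Theorem \ref{support}, the set of $HgH$ with $\End(X)_g\,S(X)\ne0$ is bounded. The volume of $H_0\cap{}^gH_0$ depends only on $HgH\Lambda_G$, because $H_0=\ker\rho$ is normal in $H$. Lemma \ref{large} thus gives a positive lower bound for $\vol(H')$, over all pairs with $S(\ind(H',\rho'))\ne0$.

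The volumes of open pro-$p$ subgroups lie in $p^{\mathbb Z}\vol(H)$. Hence there is an open pro-$p$ subgroup $U$ of minimal volume such that $V=S(\ind(U,\tau))\ne0$ for some $\tau$. We may take $\tau$ indecomposable. By minimality, $(U,\tau)$ is a source pair and ${\mathfrak a}V=0$. By Lemma \ref{brauer}(c) a power of ${\mathfrak r}$ kills the simple module $V$, so ${\mathfrak r}V=0$. Therefore $S\cong S_{U,\tau,V}$.\eop

{\bf Remark:} Apply Theorem \ref{support} to $S_{U,V}$ with $V$ trivial. It shows that $\Norm_G(U)/U$ contains the central subgroup $\Lambda_G$ with finite index. The modules $V$ above are thus given by central characters and irreducible projective representations of finite groups.

\subsection{All simple modules}

{\bf Definition:} A {\it parameter} is a quadruple $(Q,U,\tau,V)$. Here $Q=MN$ is a standard parabolic subgroup, $(U,\tau)$ belongs to a fixed set of representatives of the $M$-conjugacy classes of source pairs in $M$, and $V$ is an isomorphism class of simple modules over the algebra ${\mathcal A}(U,\tau)$ formed in $M$. Let $S_{Q,U,\tau,V}$ be the unique simple subfunctor of $I_QS_{U,\tau,V}$. It exists by Theorem \ref{cusp}, Corollary \ref{findim} and Proposition \ref{socle}(b). For trivial $\tau$ we write $S_{Q,U,V}$.

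\begin{satz}\label{main} (a) The assignment $(Q,U,\tau,V)\mapsto S_{Q,U,\tau,V}$ is a bijection from the set of parameters to the set of isomorphism classes of simple objects of $\cF_G$.

(b) Let $(J,\sigma)$ be any pair in $G$. The non-zero ones among the modules
$$S_{Q,U,\tau,V}(\ind_J^G\sigma)\ \subset\ S_{U,\tau,V}\big((\ind_J^G\sigma)_N\big)$$
form a complete list, without repetition, of the simple left $\cH(G,J,\sigma)$-modules. All of them are finite dimensional.
\end{satz}

\pf (a) Let $S$ be simple. Since $O_GS=S$, there is a minimal $Q$ with $O_QS\ne0$. The functor $O_QS$ is simple by Proposition \ref{socle}(a), and it is cuspidal by transitivity. By Theorem \ref{cusp} it is some $S_{U,\tau,V}$. As $S$ embeds into $I_QO_QS$, we get $S\cong S_{Q,U,\tau,V}$.

Conversely let $S=S_{Q,U,\tau,V}$ and $S'=S_{U,\tau,V}$. For a standard parabolic subgroup $Q'=M'N'$, formula (\ref{geom}) gives
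$$O_{Q'}S\ \subset\ O_{Q'}I_QS'\ \cong\ I_{Q\cap M'}O_{Q'\cap M}S'.$$
As $S'$ is cuspidal, this vanishes unless $Q'\cap M=M$, that is, unless $Q\subset Q'$. On the other hand $O_QS\cong S'$. So $S$ determines $Q$ and $S'$. By Theorem \ref{cusp} it determines $(U,\tau,V)$ as well.

(b) This follows from (a), Lemma \ref{simple}(c) and Corollary \ref{findim}.\eop

{\bf Remark:} Transposition of coefficients identifies the opposite algebra of $\cH(G,J,\sigma)$ with $\cH(G,J,\sigma^*)$. Hence the simple right modules are finite dimensional too. They are the duals of the modules in the theorem.

\section{Trivial coefficients}

\subsection{The intertwining operator}

Let $Q=MN$, let $U$ be an open pro-$p$ subgroup of $M$, put $W=\Norm_M(U)/U$, and let $V$ be a simple $k[W]$-module. Let ${\mathsf Y}$ be an $M$-set with compact open stabilizers and finitely many orbits. Then $W$ acts on ${\mathsf Y}^U$ with finite stabilizers $W_y$. For $y\in{\mathsf Y}^U$ and $v\in V$ define a $W$-equivariant map
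$$[y,v]:{\mathsf Y}^U\longrightarrow V,\qquad y'\mapsto\sum_{w\in W,\ wy=y'}wv.$$

\begin{lem}\label{formula} The space $S_{U,V}(k[{\mathsf Y}])$ is the span of the maps $[y,v]$. In particular
$$S_{U,V}(k[{\mathsf Y}])\cong\bigoplus_{y\in W\backslash{\mathsf Y}^U}\Big(\sum_{w\in W_y}w\Big)V.$$
A morphism $k[{\mathsf Y}]\to k[{\mathsf Y}']$, $y\mapsto\sum_{y'}b_{y,y'}y'$, sends $[y,v]$ to $\sum_{y'\in{\mathsf Y}'^U}b_{y,y'}[y',v]$.
\end{lem}

\pf Put $Y=k[M/U]$. By Lemma \ref{simple}(a), $S_{U,V}(k[{\mathsf Y}])$ is a quotient of $\Hom_M(Y,k[{\mathsf Y}])\otimes V=k[{\mathsf Y}]^U\otimes V$. By the same lemma, the kernel consists of the elements which every morphism $k[{\mathsf Y}]\to Y$ sends to zero in $V$. These morphisms are the maps $y\mapsto\sum_{g\in M/U}\vartheta(g^{-1}y)gU$, where $\vartheta$ is a finitely supported $U$-invariant function on ${\mathsf Y}$. By (\ref{fixed}) and Lemma \ref{brauer}(b), such a morphism sends $(\sum_yb_yy)\otimes v$ to
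$$\sum_{y\in{\mathsf Y}^U}b_y\sum_{w\in W}\vartheta(wy)\,wv=\sum_{y'\in{\mathsf Y}^U}\vartheta(y')\sum_{y\in{\mathsf Y}^U}b_y\,[y,v](y').$$
The restriction of $\vartheta$ to ${\mathsf Y}^U$ is an arbitrary finitely supported function. So the quotient is the image of the map $(\sum_yb_yy)\otimes v\mapsto\sum_{y\in{\mathsf Y}^U}b_y[y,v]$. This also gives the effect on morphisms. For the direct sum decomposition use $[wy,wv]=[y,v]$ and evaluate at representatives of the $W$-orbits.\eop

Let $J$ be a compact open subgroup of $G$ and put ${\mathsf X}=G/J$. Then $L_Qk[{\mathsf X}]=k[N\backslash{\mathsf X}]$. The product map $N\times\oN\to G$ is a closed embedding, since orbits of unipotent groups in affine varieties are closed. Hence an $N$-orbit $y$ and an $\oN$-orbit $\overline y$ in ${\mathsf X}$ have finite intersection. Consider the formal sum with coefficients in $k$
$$R(\overline y)=\sum_{y\in N\backslash{\mathsf X}}|y\cap\overline y|\cdot y.$$

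\begin{satz}\label{explicit} (a) The sums $R(\overline y)$ are finite. They define a morphism $R:k[\oN\backslash{\mathsf X}]\to k[N\backslash{\mathsf X}]$ in $\cC_M$.

(b) The module $S_{Q,U,V}(k[{\mathsf X}])$ is the image of
$$S_{U,V}(R):S_{U,V}(k[\oN\backslash{\mathsf X}])\longrightarrow S_{U,V}(k[N\backslash{\mathsf X}]).$$

(c) The non-zero ones among these images form a complete list, without repetition, of the simple left $\cH(G,J)$-modules.
\end{satz}

\pf Take any open pro-$p$ subgroup $U$ of $M$ and a chain for $Q$, $U$ and the trivial character. Put $Y=k[M/U]$ and $L=L_Q$. Let
$$e_m:LX_m\longrightarrow\varinjlim_{m'}LX_{m'}=L\Ind_Q^GY\cong Y$$
be the canonical map. The last isomorphism is the counit; in the model of Lemma \ref{colim} it is restriction of functions to $M$. So the map $s_m:Y\to LX_m$, $U\mapsto NJ_m$, is a section of $e_m$. In particular $\ker e_0$ is finitely generated over $M$. It is therefore killed by $Lt_{0,c}$ for some $c\ge0$. By periodicity, $Lt_{m,m+c}$ kills $\ker e_m$ for every $m$.

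Fix $j\in{\mathbb Z}$. For $m'\le m$ the map $Lt_{m',m}\circ s_{m'}-s_m$ takes values in $\ker e_m$. Hence
$$s^{(j)}=Lt_{m,j}\circ s_m:Y\longrightarrow LX_j$$
does not depend on $m\le j-c$, and $Lt_{m,j}=s^{(j)}e_m$ for these $m$.

Let $f:X_j\to k[{\mathsf X}]$ be the morphism given by an element $\xi\in k[{\mathsf X}]^{J_j}$. The sum $\overline\xi=\sum_{\onu\in\oN/\oN_j}\onu\xi$ is finite at each point of ${\mathsf X}$. It is an $\oN U$-invariant function supported on finitely many $\oN$-orbits, and we view it as an element of $k[\oN\backslash{\mathsf X}]^U$. For every $m\le j-c$, the map $Lf\circ s^{(j)}$ sends the generator $U$ of $Y$ to the image of $\sum_{\onu\in\oN_m/\oN_j}\onu\xi$ in $k[N\backslash{\mathsf X}]$. A given $N$-orbit $y$ meets the supports of $\onu\xi$ for only finitely many $\onu\in\oN/\oN_j$. Letting $m\to-\infty$, we see that the coefficient of $y$ is $\sum_{x\in y}\overline\xi(x)$. Thus
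\begin{gather}(Lf\circ s^{(j)})(U)=R(\overline\xi).\label{radon}\end{gather}
In particular $R(\overline\xi)$ is a finite sum.

The elements $\overline\xi$, for varying $j$ and $\xi$, span $k[\oN\backslash{\mathsf X}]^U$. Indeed, let $x\in{\mathsf X}$ have stabilizer $G_x$. For $j$ sufficiently negative we have $N_j\subset G_x$ and $G_x\cap\oN U\subset\oN_jU$. Let $\xi$ be the characteristic function of $J_jx=\oN_jUx$. The translates of this set by $\oN/\oN_j$ partition $\oN Ux$. So $\overline\xi$ is the characteristic function of $\oN Ux$. Every $\overline y$ is fixed by some $U$, and (a) follows.

For (b) put $S'=S_{U,V}$ and $S=S_{Q,U,V}$. Apply Proposition \ref{socle}(b) to the chain starting at $J_j$. By (\ref{power}), its space $E\subset S'(LX_j)$ is the image of $S'(Lt_{m,j})$ for $m$ sufficiently negative. Since $Lt_{m,j}=s^{(j)}e_m$ and $e_m$ is split surjective, $E=\im S'(s^{(j)})$. So, for every $j$,
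$$S(k[{\mathsf X}])=\sum_{f:X_j\to k[{\mathsf X}]}\im S'(Lf\circ s^{(j)}).$$
Sum over $j$ and use (\ref{radon}) together with the preceding paragraph. We find that $S(k[{\mathsf X}])$ is the sum of the images of the $S'(Rh)$, for $h:Y\to k[\oN\backslash{\mathsf X}]$. By Lemma \ref{simple}(a) the images of the $S'(h)$ span $S'(k[\oN\backslash{\mathsf X}])$. This proves (b).

If $S_{Q,U,\tau,V}(k[{\mathsf X}])\ne0$, then $S_{U,\tau,V}(k[N\backslash{\mathsf X}])\ne0$. By Theorem \ref{cusp}(a), $\tau$ is then trivial. So (c) follows from (b) and Theorem \ref{main}.\eop

\subsection{Finiteness}

\begin{lem}\label{pi} For each compact open subgroup $J$ there is a number $d(J)$ such that all simple $\cH(G,J)$-modules have dimension at most $d(J)$.
\end{lem}

\pf By Bernstein's uniform admissibility theorem \cite{be}, the simple modules over the complex Hecke algebra of $(G,J)$ have dimension at most some $d$. They separate the elements of that algebra (\cite{bz}, 2.20). By the Amitsur--Levitzki theorem \cite{al}, the complex Hecke algebra thus satisfies the standard polynomial identity of degree $2d$. So does its subring $\End_G({\mathbb Z}[G/J])$. The identity is multilinear, so it also holds in $\cH(G,J)=\End_G({\mathbb Z}[G/J])\otimes k$.

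A simple module has finite dimension $n$ by Theorem \ref{main}. By Burnside's theorem it gives a surjection of $\cH(G,J)$ onto the algebra of $n\times n$ matrices. The latter satisfies no identity of degree less than $2n$. Hence $n\le d$.\eop

\begin{satz}\label{finite} Fix $J$. Only finitely many $(Q,U)$ occur in the parameters $(Q,U,V)$ of simple $\cH(G,J)$-modules. For each of them there are only finitely many $V$ up to twist by unramified characters of $M$.
\end{satz}

\pf If $(Q,U,V)$ occurs, then $S_{U,V}(k[M/H])\ne0$, where $M/H$ is one of the finitely many $M$-orbits in $N\backslash G/J$. We may replace $H$ by a Sylow pro-$p$ subgroup. Writing $G$ for $M$, it thus suffices to show: for an open pro-$p$ subgroup $H$ of $G$ and $X=k[G/H]$, only finitely many conjugacy classes of $U$ admit a $V$ with $S_{U,V}(X)\ne0$.

Let ${\mathcal D}$ be the set of all $HgH$ such that $\End(X)_g\,S(X)\ne0$ for at least one simple cuspidal functor $S$. Suppose that ${\mathcal D}$ is unbounded, and apply Proposition \ref{factor}. Here $X_0=k[G/J_0]$. For every simple cuspidal $S$, the endomorphism $\Phi$ is nilpotent on $S(X_0)$ by (\ref{loc}). So $\Phi^{d(J_0)}S(X_0)=0$ by Lemma \ref{pi}. For large $n$ the space $\End(X)_{g_n}$ therefore kills $S(X)$ for all these $S$ at once. This is a contradiction, so ${\mathcal D}$ is bounded.

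Let $S=S_{U,V}$ with $S(X)\ne0$. By Lemma \ref{large} there is a $g$ with $\End(X)_g\,S(X)\ne0$ such that a conjugate of $U$ contains $D=H\cap{}^gH$. The elements of $\End(X)_g$ factor through $k[G/D]$, so $S(k[G/D])\ne0$. Theorem \ref{cusp}(a) gives $\vol(U)\le\vol(D)$. Thus $U$ is conjugate to $H\cap{}^gH$ with $HgH\in{\mathcal D}$, which leaves finitely many conjugacy classes.

For the last statement, $\Lambda_M$ acts on $V$ by a character. The group $\Lambda_M$ embeds into the quotient of $M$ by the subgroup generated by all compact subgroups. This quotient is abelian and $k^\times$ is divisible, so the character extends to an unramified character of $M$. After twisting by its inverse, $V$ becomes a simple module over the finite group $W/\Lambda_M$.\eop

By \cite{ahv}, Corollary 6.9, an irreducible admissible representation of $G$ is supersingular (equivalently, supercuspidal) if and only if it is killed by both adjoints of $\Ind_Q^G$, for all $Q\ne G$.

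\begin{kor}\label{susi} Fix $J$ and a smooth character $\zeta$ of the center of $G$. Let $\pi$ run through the irreducible admissible supersingular representations of $G$ with central character $\zeta$.

(a) For each $\pi$, the Hecke operators $[JgJ]$ which are non-zero on $\pi^J$ belong to a bounded set of double cosets.

(b) Only finitely many simple $\cH(G,J)$-modules occur as composition factors of the modules $\pi^J$.

(c) If $\zeta$ has finite order, there is one finite field which contains the eigenvalues of all $[JgJ]$ on all $\pi^J$.
\end{kor}

\pf The functor $S_\pi(X)=\Hom_G(X,\pi)^*$ belongs to $\cF_G$ and has finite dimensional values. By Lemma \ref{colim}, the dual of $(O_QS_\pi)(Y)$ is $\Hom_G(\Ind_Q^GY,\pi)$. This is zero for $Q\ne G$. So $S_\pi$ is cuspidal, and (a) follows from Theorem \ref{support}.

Let $X=k[G/J]$, and let $E'\subset E''$ be submodules of $S_\pi(X)=(\pi^J)^*$ with simple quotient. Divide the subfunctor generated by $E''$ by the one generated by $E'$. The result is generated by its value $E''/E'$ at $X$. As in Lemma \ref{simple}, it has a simple quotient with the same value at $X$. This quotient is cuspidal, because the $O_Q$ are exact. So $E''/E'\cong S_{U,V}(X)$ for some $U\subset G$ and some $V$. By Theorem \ref{finite} there are finitely many possible $U$. For each of them, $\zeta$ prescribes the character of $\Lambda_G$ on $V$, which leaves finitely many $V$. This proves (b).

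If $\zeta$ has finite order, each such $V$ is a representation of a finite quotient of $W$. So it is defined over a finite field. Now (c) follows from Lemma \ref{formula}.\eop

\section{Examples}

\subsection{The group ${\rm PGL}_2(F)$ at spherical level}

This familiar case shows how the parameters look. Let $G={\rm PGL}_2(F)$ and $J={\rm PGL}_2({\mathcal O})$. Then ${\mathsf X}$ is the vertex set of the tree, and $\cH(G,J)=k[T]$ with $T$ the adjacency operator. The simple modules are $T\mapsto\lambda$ for $\lambda\in k$. They arise as follows.

(1) Let $Q$ be the Borel subgroup, $U$ the maximal pro-$p$ subgroup of the torus, and $V$ an unramified character. Then $S_{U,V}(k[N\backslash{\mathsf X}])$ is a line, on which $T$ acts by an arbitrary $\lambda\in k^\times$. An $N$-orbit and an $\oN$-orbit meet in $0$, $1$, $q-1$, $q(q-1),\ldots$ points. Accordingly $S_{U,V}(R)$ is $\lambda^2-1$, up to a unit. We obtain the modules with $\lambda\ne0,\pm1$.

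(2) Let $Q=G$ and let $U$ be a pro-$p$ Iwahori subgroup. Then ${\mathsf X}^U$ consists of the two ends of an edge, and $W={\mathbb F}_q^\times\rtimes{\mathbb Z}/2$. The characters of ${\mathbb Z}/2$ give $\lambda=\pm1$.

(3) Let $Q=G$ and let $U$ be the first congruence subgroup of $J$. Then ${\mathsf X}^U$ consists of a vertex and its neighbours, and $W={\rm PGL}_2({\mathbb F}_q)$. Let $V$ be the Steinberg module. In Lemma \ref{formula} the central vertex contributes $0$, and the neighbours contribute a line. This gives $\lambda=0$.\medskip

{\bf Remark:} Case (2) contains the Hecke module of the trivial representation of $G$. So cuspidality in our sense is weaker than supersingularity, and at pro-$p$ Iwahori level our labels differ from those of \cite{abe}.

\subsection{Principal congruence subgroups of ${\rm GL}_d(F)$}

\begin{pro} Let $G={\rm GL}_d(F)$ and $K_n=1+\varpi^n{\rm M}_d({\mathcal O})$ with $n\ge1$. The simple $\cH(G,K_n)$-modules are in bijection with the sequences
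$$(d_1,V_1,c_1),\ldots,(d_r,V_r,c_r),$$
where $d=d_1+\dots+d_r$ with $d_i\ge1$, where $V_i$ is an irreducible $k$-representation of ${\rm GL}_{d_i}({\mathbb F}_q)$, and where $c_i\in k^\times$. In particular the set of parameters does not depend on $n$.
\end{pro}

\pf Let $Q=MN$ with $M=\prod_i{\rm GL}_{d_i}(F)$, and put $M_n=M\cap K_n$. Then
$$\Norm_M(M_n)/M_n=\prod_i\big(\varpi^{\mathbb Z}\times{\rm GL}_{d_i}({\mathcal O}/\varpi^n)\big).$$
Normal finite $p$-subgroups act trivially on simple modules. So the simple modules $V$ of this group correspond to the families $(V_i,c_i)_i$. Every $(Q,M_n,V)$ occurs at level $K_n$: apply Proposition \ref{socle}(b) to a chain with $J_0=K_n$.

It remains to exclude all other $U$. By the Iwasawa decomposition, $N\backslash G/K_n$ is a disjoint union of copies of $M/M_n$. So let $Y=k[M/M_n]$ and suppose that $S_{U,V}(Y)\ne0$. We have to show that $U$ is conjugate to $M_n$.

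Put ${\mathfrak A}=\prod_i{\rm M}_{d_i}({\mathcal O})$, so that ${}^gM_n=1+\varpi^n\cdot{}^g{\mathfrak A}$ for $g\in M$. Define $\ell(g)$ by $q^{\ell(g)}=[{\mathfrak A}:{\mathfrak A}\cap{}^g{\mathfrak A}]$. The function $\ell$ is bi-invariant under ${\mathfrak A}^\times$, and it vanishes exactly on $\Norm_M(M_n)$. For $\varpi^\lambda={\rm diag}(\varpi^{\lambda_1},\ldots,\varpi^{\lambda_d})$ we have $\ell(\varpi^\lambda)=\sum|\lambda_i-\lambda_j|$, summed over the $i<j$ lying in a common block.

We claim that $\ell$ defines a grading of $\End_M(Y)$. In the sum (\ref{conv}) for $(f'f)(g)$, only the cosets $xM_n$ fixed by the pro-$p$ group $M_n\cap{}^gM_n$ contribute. For these we have ${\mathfrak A}\cap{}^g{\mathfrak A}\subset{}^x{\mathfrak A}$. We must deduce that $\ell(g)=\ell(x)+\ell(x^{-1}g)$. By the Cartan decomposition we may assume $g=\varpi^\lambda$. Then ${}^x{\mathfrak A}$ contains the diagonal idempotents. So the lattice $x{\mathcal O}^d$ is the direct sum of its intersections with the coordinate axes, that is, $x\in\varpi^\mu{\mathfrak A}^\times$ for some $\mu$. Comparing matrix entries gives
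$$\mu_i-\mu_j\le\max(0,\lambda_i-\lambda_j)$$
for all $i,j$ in a common block. Exchanging $i$ and $j$, we see that $\mu_i-\mu_j$ lies between $0$ and $\lambda_i-\lambda_j$. This proves the claim.

The ideal ${\mathfrak r}$ of $\End_M(Y)$ is the part of positive degree. By Theorem \ref{support}, all elements of sufficiently large degree kill $S_{U,V}(Y)$. So a power of ${\mathfrak r}$ kills this simple module, and hence ${\mathfrak r}$ does. Therefore $S_{U,V}\cong S_{M_n,V'}$ for some $V'$, and $U$ is conjugate to $M_n$ by Theorem \ref{cusp}.\eop

\begin{thebibliography}{99}

\bibitem{abe} N. Abe, Modulo $p$ parabolic induction of pro-$p$-Iwahori Hecke algebra, J. Reine Angew. Math. 749 (2019).

\bibitem{ahv} N. Abe, G. Henniart, M.-F. Vign\'eras, Modulo $p$ representations of reductive $p$-adic groups: functorial properties, Trans. Amer. Math. Soc. 371 (2019). Numbering as in arXiv:1703.05599.

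\bibitem{al} S. A. Amitsur, J. Levitzki, Minimal identities for algebras, Proc. Amer. Math. Soc. 1 (1950).

\bibitem{ars} M. Auslander, I. Reiten, S. Smal{\o}, Representation theory of Artin algebras, Cambridge University Press (1995).

\bibitem{bl} L. Barthel, R. Livn\'e, Irreducible modular representations of ${\rm GL}_2$ of a local field, Duke Math. J. 75 (1994).

\bibitem{be} I. N. Bernstein, All reductive $p$-adic groups are tame, Funct. Anal. Appl. 8 (1974).

\bibitem{bz} I. N. Bernstein, A. V. Zelevinsky, Representations of the group ${\rm GL}(n,F)$ where $F$ is a non-archimedean local field, Russian Math. Surveys 31 (1976).

\bibitem{bp} C. Breuil, V. Pa\v{s}k\=unas, Towards a modulo $p$ Langlands correspondence for ${\rm GL}_2$, Mem. Amer. Math. Soc. 216 (2012).

\bibitem{bro} M. Brou\'e, On Scott modules and $p$-permutation modules: an approach through the Brauer morphism, Proc. Amer. Math. Soc. 93 (1985).

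\bibitem{dat} J.-F. Dat, $\nu$-tempered representations of $p$-adic groups, I: $l$-adic case, Duke Math. J. 126 (2005).

\bibitem{em} M. Emerton, Ordinary parts of admissible representations of $p$-adic reductive groups I, Ast\'erisque 331 (2010).

\bibitem{hvcomp} G. Henniart, M.-F. Vign\'eras, Comparison of compact induction with parabolic induction, Pacific J. Math. 260 (2012).

\bibitem{hvsat} G. Henniart, M.-F. Vign\'eras, A Satake isomorphism for representations modulo $p$ of reductive groups over local fields, J. Reine Angew. Math. 701 (2015).

\bibitem{hersat} F. Herzig, A Satake isomorphism in characteristic $p$, Compos. Math. 147 (2011).

\bibitem{hergln} F. Herzig, The classification of irreducible admissible mod $p$ representations of a $p$-adic ${\rm GL}_n$, Invent. Math. 186 (2011).

\bibitem{hms} M. Hoff, S. D. Meier, M. Spie{\ss}, On the right derived functors of ordinary parts, with an appendix joint with C. Heyer, arXiv:2508.14598.

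\bibitem{oll} R. Ollivier, Compatibility between Satake and Bernstein isomorphisms in characteristic $p$, Algebra Number Theory 8 (2014).

\bibitem{ren} D. Renard, Repr\'esentations des groupes r\'eductifs $p$-adiques, Cours Sp\'ecialis\'es 17, Soc. Math. France (2010).

\bibitem{the} J. Th\'evenaz, $G$-algebras and modular representation theory, Oxford University Press (1995).

\bibitem{tw} J. Th\'evenaz, P. Webb, The structure of Mackey functors, Trans. Amer. Math. Soc. 347 (1995).

\bibitem{vigadj} M.-F. Vign\'eras, The right adjoint of the parabolic induction, in: Arbeitstagung Bonn 2013, Progr. Math. 319, Birkh\"auser (2016).

\bibitem{vig3} M.-F. Vign\'eras, The pro-$p$-Iwahori Hecke algebra of a reductive $p$-adic group III, J. Inst. Math. Jussieu 16 (2017).

\bibitem{yos} T. Yoshida, On $G$-functors II: Hecke operators and $G$-functors, J. Math. Soc. Japan 35 (1983).

\end{thebibliography}

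\end{document}
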